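\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Jbar}{\overline{J}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
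\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title[A criterion for multiplicative decompositions]{A criterion for multiplicative decompositions of compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which compactified Jacobian fibrations carry a multiplicative splitting of the perverse filtration. The answer is governed by one line bundle: the sheaf of relative $2$-forms of the family of curves, which lives on the critical locus.

If its rational first Chern class vanishes, we prove that the decomposition theorem is multiplicative, for arbitrary planar singularities. This includes the Lagrangian case, as well as curves on Enriques and bielliptic surfaces and all one-parameter families. The proof extends ``multiplication by $p$'' over the singular fibers, using Frobenius-constant quantization in characteristic $p$.

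Conversely, over a projective base the condition is necessary in genus at least $2$ whenever the critical locus is irreducible or the curves are nodal. This follows from universal formulas for powers of the theta divisor. In particular, a sufficiently ample linear system on a surface gives a multiplicative splitting if and only if the canonical class of the surface is numerically trivial.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Varieties are defined over $\BC$ unless we say otherwise. For an abelian scheme, the eigenspaces of the multiplication maps $[N]$ give the Beauville decomposition \cite{B, DM}. It splits the Leray filtration, and it respects the cup-product because $[N]^*$ is a ring homomorphism. When singular fibers are present, $[N]$ is only a rational map, and the existence of such a decomposition becomes a delicate matter.

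Let $q: C\to B$ be a flat projective family of integral locally planar curves of arithmetic genus $g\geq 1$ over a nonsingular quasi-projective variety. Let $\pi:\Jbar_C\to B$ be its compactified Jacobian, which we assume to have nonsingular total space.\footnote{We use sheaves of degree $g-1$. The degree plays no role; see Section \ref{sec1.2}.} The decomposition theorem \cite{BBD} gives
\begin{equation}\label{DT}
R\pi_*\BQ\simeq\bigoplus_{i=0}^{2g}\CH_i,\qquad \CH_i:={}^{\mathfrak p}\CH^{i+\dim B}(R\pi_*\BQ)[-i-\dim B].
\end{equation}
An isomorphism (\ref{DT}) is a \emph{multiplicative decomposition} if the cup-product sends $\CH_i\otimes\CH_j$ to $\CH_{i+j}$. It then induces a \emph{multiplicative splitting} of the perverse filtration, that is, a ring grading $H^*(\Jbar_C,\BQ)=\bigoplus_i H^*_{(i)}$ with $P_k=\bigoplus_{i\leq k}H^*_{(i)}$.

\begin{question}\label{Q}
Which families $C\to B$ admit a multiplicative decomposition, or a multiplicative splitting?
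\end{question}

This is the multiplicative part of the main question of Bae--Maulik--Shen--Yin \cite[Question 0.2]{BMSY}, and the case of compactified Jacobians of \cite[Question 0.1]{MSY2}, which extends a question of Voisin \cite{V}. In \cite{BMSY}, a multiplicative splitting is obtained for linear systems on $K3$ surfaces, and is ruled out for certain families of nodal curves. Very recently, Maulik--Shen--Yin \cite[Theorem 0.7]{MSY2} constructed a multiplicative decomposition whenever $\pi$ is Lagrangian.

We show that these results are accounted for by a single cohomology class. Let $Z\subset C$ be the critical scheme of $q$, and let $\nu:Z\to B$ be the projection, which is finite. The sheaf $\Omega^2_{C/B}$ is supported on $Z$, where it is a line bundle. We set
\[
\kappa:=c_1(\Omega^2_{C/B})\in H^2(Z,\BQ).
\]
At a node, $\kappa$ is the sum $\psi_1+\psi_2$ of the cotangent classes of the two branches. For curves moving on a fixed surface $S$, it is the pullback of $K_S$.

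\begin{thm}\label{thmA}
If $\kappa=0$, then $\pi$ admits a multiplicative decomposition. It can be chosen so that the normalized theta divisor $\Theta$ lies in $H^2_{(2)}$; in particular $\Theta^{g+1}=0$.
\end{thm}

No assumption is made on the singularities, and no symplectic form is needed. The condition $\kappa=0$ holds in each of the following cases:
\begin{enumerate}
\item[(i)] $\pi$ is Lagrangian (Proposition \ref{lag});
\item[(ii)] the curves lie on a fixed $K3$, abelian, Enriques, or bielliptic surface;
\item[(iii)] $\dim B=1$;
\item[(iv)] the family is arbitrary, and $B$ is replaced by a small Zariski neighborhood of any given point.
\end{enumerate}
By (iv), the failure of multiplicativity is always a global phenomenon. Our second result detects it. The scheme $Z$ has pure dimension $\dim B-1$, and we write $\nu_*:H^k(Z,\BQ)\to H^{k+2}(B,\BQ)$ for the pushforward against its fundamental cycle.

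\begin{thm}\label{thmB}
Let $g\geq 2$. If the perverse filtration of $H^*(\Jbar_C,\BQ)$ has a multiplicative splitting, then
\[
\nu_*\kappa=0\in H^4(B,\BQ),\qquad \nu_*(\kappa^2)=0\in H^6(B,\BQ).
\]
\end{thm}

Together, the two theorems give the following answer to Question \ref{Q}.

\begin{thm}\label{thmC}
Let $g\geq2$ and let $B$ be projective. Assume that $Z$ is irreducible, or that all fibers of $C\to B$ are at worst nodal. The following are equivalent:
\begin{enumerate}
\item[(a)] $\pi$ admits a multiplicative decomposition;
\item[(b)] the perverse filtration of $H^*(\Jbar_C,\BQ)$ has a multiplicative splitting;
\item[(c)] $\Theta^{g+1}=0$;
\item[(d)] the line bundle $\Omega^2_{C/B}$ on $Z$ is numerically trivial.
\end{enumerate}
\end{thm}

Thus, for these families, the obstruction coming from the theta divisor that was found in \cite{BMSY} is the only one. For linear systems we obtain a classification.

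\begin{cor}\label{corD}
Let $L$ be an ample line bundle of arithmetic genus $g\geq 2$ on a nonsingular projective surface $S$. Let $B\subset|L|$ be an open set of integral curves over which $\Jbar_C$ is nonsingular, and assume that $B$ contains a linear subspace $\BP^3$.\footnote{Such a $B$ exists when $L$ is a high enough multiple of an ample class. The curves of a general $\BP^3$ are then integral of total Milnor number at most $3$, and $|L|$ is versal for their singularities.} Then conditions (a), (b), (c) above are equivalent, and they hold if and only if $S$ is a $K3$, abelian, Enriques, or bielliptic surface.
\end{cor}

Our results concern the cup-product. We do not address stability under Arinkin's Fourier transform, which is the other requirement in \cite[Question 0.2]{BMSY}, nor the lifting to Chow motives conjectured in \cite[Section 3]{BMSY}.

\section{Critical loci, theta divisors, and decompositions}

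In this section we describe the class $\kappa$ and prove two descent lemmas. We then show that a multiplicative decomposition, if it exists, can be chosen canonically. This will allow us to construct it after a base change.

\subsection{The critical locus}
Locally $C$ is a divisor $\{f=0\}$ in a smooth surface over $B$ with \'etale coordinates $x,y$. Then
\[
Z=\{f=f_x=f_y=0\},\qquad \Omega^2_{C/B}=\CO_Z\,dx\wedge dy .
\]
Since $\Jbar_C$ is nonsingular, the general curve is nonsingular. So $Z$ is empty or a local complete intersection of dimension $\dim B-1$. Let $N:=\mathcal{E}xt^1(\Omega^1_{C/B},\CO_C)$, which is locally the restriction to $Z$ of the normal bundle of $\{f=0\}$. By adjunction,
\[
\omega_{C/B}|_Z\simeq\Omega^2_{C/B}\otimes N .
\]
We write $K:=c_1(\omega_{C/B})$. Its restriction to the locus of nodes vanishes, because the residue trivializes $\omega_{C/B}$ there up to sign.

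\begin{prop}\label{lag}
If $\pi$ is Lagrangian for a symplectic form on $\Jbar_C$, then $\kappa=0$.
\end{prop}

\begin{proof}
The action of $J:=\Pic^0_{C/B}$ and the Hamiltonian vector fields define maps from $R^1q_*\CO_C$ and from $\Omega^1_B$ to the sheaf of vertical vector fields. Evaluation along a local section through the locus of line bundles is injective on this sheaf, and its composition with either map is an isomorphism. So both maps are isomorphisms, and we identify $R^1q_*\CO_C=\Omega^1_B$. Then the Lie algebra of the stabilizer of a point $F\in\Jbar_C$ is the annihilator of the image of $d\pi_F$.

Let $z\in Z$ lie over $b$, and let $F$ be a twist of the maximal ideal $\mathfrak m_z\subset\CO_{C_b}$ by a line bundle. The Abel map shows that the image of $d\pi_F$ contains that of $dq_z$. The annihilator of the latter is the image of $N_z^\vee\to\Omega^1_{B,b}$, $f\mapsto df$. On the other hand, the Lie algebra of the stabilizer contains the line
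\[
\mathcal{E}nd(\mathfrak m_z)/\CO_{C_b}\hookrightarrow H^1(C_b,\CO_{C_b}),
\]
which is dual to the evaluation of $H^0(C_b,\omega_{C_b})$ at $z$. Hence $N^\vee$ and $\omega_{C/B}^\vee$ define the same line subbundle of $\nu^*\Omega^1_B$ on $Z_{\mathrm{red}}$.
\end{proof}

\subsection{Descent}\label{sec1.2}
In this subsection $X$ is a variety over an algebraically closed field. The coefficient field $\Lambda$ is $\BQ$ in the complex case and $\BQ_\ell$ in general.

\begin{lem}\label{descent}
Let $T_1\to T_2$ be a morphism between smooth $X$-spaces of finite type which induces isomorphisms on the cohomology of all geometric fibers over $X$. Then for $A_1,A_2\in D^b_c(X,\Lambda)$, the pullback
\[
\Hom(A_1|_{T_2},A_2|_{T_2})\to\Hom(A_1|_{T_1},A_2|_{T_1})
\]
is bijective.
\end{lem}

\begin{proof}
For $t:T\to X$ smooth we have $\Hom(t^*A_1,t^*A_2)=\Hom(A_1\otimes Rt_!t^!\Lambda,A_2)$. The stalks of $Rt_!t^!\Lambda$ compute the homology of the fibers of $t$.
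\end{proof}

\begin{lem}\label{twist}
Let $J\to X$ be the Jacobian of a family of integral curves. Let $Q$ be a $J$-torsor admitting a morphism $Q\to J$ which is equivariant for $[m]:J\to J$, for some $m\geq1$. Let $A_1,A_2$ be algebra objects of $D^b_c(X,\Lambda)$. Then any algebra isomorphism $A_1|_Q\simeq A_2|_Q$ induces an algebra isomorphism $A_1\simeq A_2$ with the same effect on stalks.
\end{lem}

\begin{proof}
On a connected commutative algebraic group, $[m]$ induces an isomorphism on cohomology. By Lemma \ref{descent}, the given isomorphism comes from a unique algebra isomorphism over $J$. We restrict it to the zero section. The claim on stalks holds because the fibers of $J$ are connected.
\end{proof}

The lemma applies to $Q=\Pic^d_{C/B}$, using $L\mapsto L^{\otimes m}(-d)$ where $\CO(1)$ has relative degree $m$. Consequently the algebra $R\pi_*\Lambda$ does not depend on the degree of the compactified Jacobian. On stalks, the identifications are given by translations.

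\subsection{The theta divisor}\label{sec1.3}
By the support theorem \cite{Ngo, MY, MS}, each $\CH_i$ is a shift of the intermediate extension of $\wedge^iR^1\pi_*\BQ$ from the locus of nonsingular curves. In particular, an endomorphism of $\CH_i$ is determined by its restriction to that locus.

We will use the following standard fact. If an endomorphism of $R\pi_*\Lambda$ acts on the $\CH_i$ by pairwise distinct scalars $c_i$, then it is annihilated by $\prod_i(t-c_i)$, and its eigenprojectors define a decomposition (\ref{DT}). This is seen by induction on the perverse truncations; compare \cite[Lemma 2.1]{V}.

Let $\theta=-c_1(R\Gamma(F))$ be the class of the theta divisor $\{F\mid H^0(F)\neq0\}\subset\Jbar_C$. It is relatively ample \cite{E1}. The \emph{normalized theta divisor} is
\[
\Theta:=\theta-\pi^*\pi_*\frac{\theta^{g+1}}{(g+1)!},\qquad\text{so that}\quad\pi_*\Theta^{g+1}=0 .
\]
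Deligne \cite[Section 2]{D} attaches to the Lefschetz operator $\Theta$ a distinguished isomorphism (\ref{DT}), which we call the \emph{canonical decomposition}. It commutes with smooth base change and with extension of coefficients. It is the only decomposition, inducing the identity on perverse cohomology, for which $\Theta$ can be homogeneous of weight $2$.

\begin{prop}\label{canonical}
\begin{enumerate}
\item[(a)] If $\pi$ admits a multiplicative decomposition with coefficients in $\BQ$ or $\BQ_\ell$, then the canonical decomposition is multiplicative and $\Theta\in H^2_{(2)}$.
\item[(b)] If the perverse filtration of $H^*(\Jbar_C,\BQ)$ has a multiplicative splitting, then $\Theta^{g+1}=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The involution $\tau:F\mapsto\mathcal{H}om(F,\omega)$ fixes $\Theta$ and acts on $\CH_i$ by $(-1)^i$. In either case, let $D$ be the derivation acting by $i$ on the $i$-th summand. Then $\frac12(D+\tau^*D\tau^*)$ is a derivation which commutes with $\tau^*$ and acts by $i$ on the $i$-th graded piece. Passing to its eigenspaces, we may assume that the summands are preserved by $\tau^*$.

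Write $\Theta=\Theta_0+\Theta_1+\Theta_2$ with $\Theta_i\in H^2_{(i)}$. Invariance under $\tau$ gives $\Theta_1=0$, and $\Theta_0=\pi^*\alpha$ for some $\alpha\in H^2(B)$. By multiplicativity $\Theta_2^{g+1}=0$, so
\[
0=\pi_*(\Theta-\pi^*\alpha)^{g+1}=-(g+1)!\,\alpha .
\]
Hence $\Theta=\Theta_2$, which proves (b). In case (a), the operator $\Theta$ is now homogeneous, so the decomposition is the canonical one.
\end{proof}

\subsection{Relations to other work}
The perverse \emph{filtration} of $\pi$ is always multiplicative \cite{MSY1}. The splitting in \cite{BMSY} comes from compact hyper-K\"ahler geometry. The decomposition in \cite{MSY2} comes from the Fourier--Mukai transform and a deformation quantization of the symplectic manifold $\Jbar_C$ in characteristic $0$; it applies also in the analytic category, and gives the multiplicative splitting for an individual planar singularity. We do not use the Fourier--Mukai transform, and what we quantize is an infinitesimal neighborhood of the curve.

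The idea of composing Frobenius with a specialization map is due to de Cataldo--Zhang \cite{dCZ} and de Cataldo--Maulik--Shen--Zhang \cite{dCMSZ}, who applied it to the degeneration of flat connections to Higgs bundles. There the relevant Azumaya algebra is that of differential operators \cite{G}. Our algebra $\CA$ is a substitute for it on an abstract family of curves, and is built from the local theory of Bezrukavnikov--Kaledin \cite{BK}. For a statement like Lemma \ref{twist} in the Hitchin setting, see \cite{FZ}.

For stable curves, pushforwards of powers of the theta divisor are studied in \cite{BMSY, BMP} by means of double ramification cycles. For Theorem \ref{thmB} we need such formulas in the presence of arbitrary planar singularities.

\section{Proof of Theorem \ref{thmA}}

The main step is the following extension of ``multiplication by $p$''.

\begin{prop}\label{endo}
Assume that $B$ is affine and that $\Omega^2_{C/B}$ is generated by a global section $\sigma$. Fix a prime $\ell$. Then for some prime $p$, the algebra $R\pi_*\BQ_\ell$ has an endomorphism $\phi$ which acts by $p$ on $R^1\pi_*\BQ_\ell$ over the locus of nonsingular curves.
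\end{prop}

On an abelian variety in characteristic $p$, the map $[p]$ is the composition of Frobenius and Verschiebung. Frobenius is defined on every compactified Jacobian. We will realize Verschiebung as a specialization map, which is automatically a ring homomorphism.

\subsection{Reduction to Proposition \ref{endo}}
Call a smooth morphism $T\to B$ \emph{faithful} if pullback is injective on all morphism groups of $D^b_c(B,\BQ)$. Affine space bundles are faithful, and by Jouanolou's trick every quasi-projective variety has one with affine total space.

\begin{lem}\label{faithful}
If $\kappa=0$, there is a faithful morphism $T\to B$, with $T$ a nonsingular affine variety, such that $\Omega^2_{C_T/T}$ is generated by a global section.
\end{lem}

\begin{proof}
We may assume $B$ affine. Put $\mathcal L=\Omega^2_{C/B}$, and choose a vector bundle $V$ on $B$ with a surjection $V\to\nu_*\mathcal L$. For $m\geq1$ and $b\in B$, the evaluation map $V_b^{\otimes m}\to\prod_{z\in Z_b}\mathcal L_z^{\otimes m}$ is surjective. Let $U_m\subset V^{\otimes m}$ be the open set of vectors which are nonzero at all $z\in Z_b$. Its fiber over $b$ is the product of $(\BC^*)^{Z_b(\BC)}$ with an affine space. Hence $U_1\to U_m$, $v\mapsto v^{\otimes m}$, satisfies the hypothesis of Lemma \ref{descent}.

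Since $\kappa=0$, some power $\mathcal L^{\otimes m}$ has a continuous nowhere vanishing section $s$. The set
\[
\{(b,w)\in V^{\otimes m}\mid \mathrm{Re}\,(w(z)/s(z))>0\text{ for all }z\in Z_b\}\subset U_m
\]
is open with nonempty convex fibers. By a partition of unity, it has a continuous section over $B$. So $U_m\to B$ is faithful, and therefore so is $U_1\to B$. Over $U_1$ the tautological section generates $\mathcal L$. We apply Jouanolou's trick once more.
\end{proof}

Apply Proposition \ref{endo} over this $T$. By the support theorem $\phi$ acts on $\CH_i$ by $p^i$, so its eigenprojectors define a multiplicative decomposition. By Proposition \ref{canonical}(a), the canonical decomposition over $T$ is multiplicative and $\Theta$ is homogeneous. Both statements assert the vanishing of certain morphisms pulled back from $B$. By faithfulness they hold over $B$. This proves Theorem \ref{thmA}, and it remains to prove Proposition \ref{endo}.

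\subsection{A primitive of $\sigma$}
All differential forms below are relative to $B$. For a $B$-scheme $X$, we write $\CB_X$ for the Zariski sheaf $\Omega^1_{X}/d\CO_X$.

\begin{lem}\label{primitive}
\'Etale locally on $B$, there is a section $\eta\in H^0(C,\CB_C)$ with $d\eta=\sigma$.
\end{lem}

\begin{proof}
We may assume that $q$ has a section through the smooth locus, cut out near that section by a function $t$. Its complement $U$ is affine. The map $d:\Omega^1(U)\to\Omega^2(U)$ is $\CO(B)$-linear, and its target is a finite $\CO(B)$-module. It is surjective on each closed fiber, since formal $2$-forms in two variables are exact and $\Omega^2_{C_b}$ has finite length. By Nakayama's lemma, $\sigma=d\eta$ for some $\eta\in\Omega^1(U)$.

The residue of $\eta$ along the section vanishes on nonsingular fibers by the residue theorem, hence everywhere. So the polar part of $\eta$ is of the form $\sum_{j\geq2}c_jt^{-j}dt$ with $c_j\in\CO(B)$, which is exact. Thus the class of $\eta$ extends to a section of $\CB_C$.
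\end{proof}

We now reduce modulo a prime. The family, the section $\sigma$, an \'etale cover as in Lemma \ref{primitive}, and the primitives over it are all defined over a finitely generated subring of $\BC$ in which $2\ell$ is invertible. After localizing this ring, let $k$ be the algebraic closure of its residue field at a closed point, and let $p$ be the characteristic of $k$. Put $A=R\pi_*\BQ_\ell$. Generic base change identifies the groups $\Hom(A^{\otimes i},A)$, $0\leq i\leq 2$, over $\BC$ and over $k$. This is compatible with composition, tensor products, and restriction to the locus of nonsingular curves \cite[Section 6.1]{BBD}. So it suffices to construct $\phi$ over $k$.

\emph{For the rest of this section we work over $k$}, and we write $B=\Spec R$. Let
\[
\Fr:C\to C':=C\times_{B,\Fr_B}B
\]
be the relative Frobenius. We identify the underlying spaces of $C$ and $C'$. Since $B$ is affine,
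\begin{equation}\label{H2}
H^2(C',\mathcal F)=0\quad\text{for every coherent sheaf }\mathcal F\text{ on }C'.
\end{equation}
Now $d:\CB_C\to\Omega^2_C$ is a map of \emph{coherent} $\CO_{C'}$-modules. Therefore the local primitives of Lemma \ref{primitive} imply the existence of a global one. We fix
\[
\eta\in H^0(C,\CB_C),\qquad d\eta=\sigma .
\]

\subsection{Symplectic thickenings}
Suppose that an open set $U\subset C$ is a divisor $\{f=0\}$ in a smooth surface $W$ over $B$, with \'etale coordinates $x,y$. Let $U'\subset W'$ and $x',y'$ denote the Frobenius twists. The scheme $\{f^p=0\}=W\times_{W'}U'$ is finite and flat over $U'$, with structure sheaf
\begin{equation}\label{local}
\CO_{U'}[x,y]/(x^p-x',\,y^p-y').
\end{equation}
Its sheaf of $1$-forms is free on $dx,dy$.

A \emph{symplectic thickening} of an open set $U\subset C$ consists of
\begin{enumerate}
\item[$\bullet$] a closed embedding of $U'$-schemes $U\subset Y$, locally of the form $\{f=0\}\subset\{f^p=0\}$;
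\item[$\bullet$] a section $\eta_Y$ of $\CB_Y$ which restricts to $\eta$, and such that $d\eta_Y$ generates $\Omega^2_Y$.
\end{enumerate}

\begin{prop}\label{thick}
The curve $C$ has a symplectic thickening.
\end{prop}

\begin{proof}
We show that symplectic thickenings form a gerbe for the Zariski topology, and that this gerbe is neutral.

\medskip
\noindent{\bf Step 1: Local existence.} Near a closed point $u\in C$, choose $W$ and lift $\eta$ to a $1$-form on $W$. If $u\in Z$, its differential is nonzero at $u$ because $\sigma$ generates $\Omega^2_C$. If $u\notin Z$, we may assume that $df\wedge dx$ is nonzero at $u$, and we add a suitable constant multiple of $f\,dx$.

\medskip
\noindent{\bf Step 2: Local uniqueness.} Two embeddings $U\subset W_1$ and $U\subset W_2$ give locally isomorphic schemes $Y$. Indeed, the coordinates of $W_2$ restricted to $U$ lift to coordinates of $W_1$. This is automatic along $Z$, and elsewhere it is achieved by adding a multiple of the equation of $U$. Both schemes are then the same infinitesimal neighborhood of the unramified map $U\to\BA^2_B$.

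So we fix $Y$ as in (\ref{local}). Let $I=(f)$, and let $\CB^j\subset\CB_Y$ be the image of $I^j\Omega^1_Y$. We have $\CB^p=0$. Since $a\,df=-f\,da$ in $\CB_Y$, the kernel of $\CB_Y\to\CB_U$ is $\CB^1$.

For $j\geq1$ and $v=a\partial_x+b\partial_y$ with $a,b\in I^j$, let $\gamma_v$ be the $U'$-endomorphism $(x,y)\mapsto(x+a,y+b)$ of $Y$. We claim that
\begin{equation}\label{moser}
\gamma_v^*\eta_Y\equiv\eta_Y+\iota_v\,d\eta_Y\mod\CB^{2j}.
\end{equation}
It suffices to treat a form $r\,ds$. Put $\delta=\gamma_v^*-1$, so that $\delta r\equiv v(r)$ modulo $I^{2j}$. Modulo exact forms,
\[
\delta(r\,ds)=\delta r\,ds-\delta s\,dr+\tfrac12(\delta r\,d\delta s-\delta s\,d\delta r).
\]
The terms involving $df$ cancel in the last bracket, which therefore lies in $I^{2j}\Omega^1_Y$. This proves (\ref{moser}).

Let $\eta_1,\eta_2$ be two structures of symplectic thickening on $Y$ which agree modulo $\CB^j$. Since $d\eta_1$ is nondegenerate, (\ref{moser}) gives locally some $v\in I^jT_Y$ with $\gamma_v^*\eta_1\equiv\eta_2$ modulo $\CB^{j+1}$. Then $\gamma_v^*d\eta_1\equiv d\eta_2$ modulo $I$. So the Jacobian of $\gamma_v$ is invertible, and $\gamma_v$ is an automorphism. Induction from $j=1$ to $j=p$ proves local uniqueness.

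\medskip
\noindent{\bf Step 3: Automorphisms.} Let $\CG^j$ be the sheaf of automorphisms of a symplectic thickening which are the identity modulo $I^j$. Thus $\CG^1$ is the whole automorphism group and $\CG^p$ is trivial. For $1\leq j<p$, consider the coherent $\CO_{U'}$-module
\[
\CK^j:=\ker\left(I^jT_Y/I^{j+1}T_Y\to\CB_Y/\CB^{j+1},\quad v\mapsto\iota_v\,d\eta_Y\right).
\]
If $v=f^jv_0$ lies in $\CK^j$, then applying $d$ gives $j\,v_0(f)\in I$. Hence $v_0$ is tangent to $U$, and
\[
\CK^j\subset(I/I^2)^{\otimes j}\otimes\mathcal{D}er_B(\CO_U).
\]
By (\ref{moser}), any $\gamma_v\in\CG^j$ has $v\in\CK^j$. The case $j=1$ shows that $\CG^1$ acts trivially on $I/I^2$, hence on every $\CK^j$. It follows that $\gamma_v\mapsto v$ is an injective homomorphism $\CG^j/\CG^{j+1}\to\CK^j$. It is surjective by the induction of Step 2.

So the $\CK^j$ glue to coherent sheaves on $C'$, and the automorphism groups of our gerbe have a finite central filtration with quotients $\CK^j$. The successive obstructions to a global object lie in the groups $H^2(C',\CK^j)$, which vanish by (\ref{H2}).
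\end{proof}

\subsection{Quantization}
Consider the restricted Weyl algebra
\[
\mathsf W_h=k[[h]]\langle x,y\rangle/(yx-xy-h,\ x^p,\ y^p),\qquad \mathsf W_0=\mathsf W_h/h .
\]
It is free of rank $p^2$ over $k[[h]]$, and becomes a matrix algebra after inverting $h$. Let $G$ be the group scheme of its $k[[h]]$-linear automorphisms. Let $G_0$ be the group scheme of automorphisms of $\mathsf W_0$ which preserve $y\,dx$ modulo exact forms. Bezrukavnikov and Kaledin \cite{BK} proved that, for $p>2$, inner automorphisms and reduction modulo $h$ give an exact sequence
\begin{equation}\label{BKseq}
1\to \mathsf W_h^\times/k[[h]]^\times\to G\to G_0\to1
\end{equation}
of group schemes; see also \cite[Section 1.8]{BV}.

\begin{prop}\label{quant}
There exist an irreducible variety $T$, a smooth morphism $T\to B\times\BA^1_h$ with a section over $B\times\{0\}$, and a sheaf of algebras $\CA$ on $C'_T$, locally free of rank $p^2$, such that
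\begin{enumerate}
\item[(a)] over $T_*=\{h\neq0\}$, the algebra $\CA$ is Azumaya;
\item[(b)] over $T_0=\{h=0\}$, there is a surjection $\CA\to\Fr_*\CO_{C_{T_0}}$ with nilpotent kernel.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(Y,\eta_Y)$ be a symplectic thickening of $C$. Locally for the fppf topology on $C'$, it is isomorphic to the constant family $(\Spec\mathsf W_0,y\,dx)$. This is the Darboux lemma of \cite{BK}, and we recall the argument. After extracting $p$-th roots of $x',y'$ in (\ref{local}), we may assume $x^p=y^p=0$. Put $\mathfrak m=(x,y)$. After a linear change of coordinates, $\eta_Y\equiv y\,dx$ modulo $\mathfrak m^2\Omega^1_Y$ and exact forms. For $v\in\mathfrak m^jT_Y$ with $j\geq2$, the substitution $\gamma_v$ changes $\eta_Y$ by $\iota_vd\eta_Y$ modulo $\mathfrak m^{2j-1}\Omega^1_Y$. So the remaining terms are removed inductively.

We obtain a $G_0$-torsor on $C'$, which we lift along (\ref{BKseq}). The kernel is filtered by the images of $1+h^n\mathsf W_h$ for $n\geq1$. The first quotient $\mathsf W_0^\times/\BG_m$ is commutative and killed by $p$. The anti-automorphism $(x,y,h)\mapsto(x,y,-h)$ of $\mathsf W_h$ induces an involution of $G$, which is trivial on $G_0$ and is the inversion on $\mathsf W_0^\times/\BG_m$. As $p$ is odd, its fixed points split the first extension of $G_0$, and the torsor lifts. All further quotients are the vector group $\mathsf W_0/k$. The corresponding obstructions lie in $H^2(C',\CO_Y/\CO_{C'})=0$.

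Twisting $\mathsf W_h/h^n$ by these torsors and applying Grothendieck's existence theorem, we get a locally free algebra $\CA$ on $C'\times_B\Spec R[[h]]$ with $\CA/h=\CO_Y$. The determinant of $\CA\otimes\CA^{\mathrm{op}}\to\mathcal{E}nd(\CA)$ generates the ideal of a fixed power of $h$, since this holds modulo every $h^n$. So $\CA$ is Azumaya where $h\neq0$.

Finally, by Popescu's theorem \cite{P}, the ring $R[[h]]$ is a filtered colimit of smooth $R[h]$-algebras. The algebra $\CA$ and the properties (a), (b) descend to one of them, which we may take to be a domain. Let $T$ be its spectrum. The map to $R[[h]]/h=R$ provides the section.
\end{proof}

\subsection{Verschiebung as a specialization map}
We now prove Proposition \ref{endo}. Let $A'$ be the analogue of $A=R\pi_*\BQ_\ell$ for the family $C'\to B$, and let $J'=\Pic^0_{C'/B}$. We use Section \ref{sec1.2} to identify these algebras in all degrees.

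\medskip
\noindent{\bf Step 1: Splitting bundles.} An Azumaya algebra on a curve over an algebraically closed field is split, and splittings are unobstructed. So \'etale locally on $T_*$ there is an $\CA$-module $\CV$ which is locally free of rank $p$ over the curve, and it is unique up to tensoring with a line bundle. Since $T_*$ is connected, $\chi(\CV)$ is constant modulo $p$. We fix an integer $\chi$ in this class.

The modules $\CV$ with $\chi(\CV)=\chi$ form a torsor $Q\to T_*$ under $J'$. A suitable power of $\det\CV$, twisted to degree $0$, defines a morphism $Q\to J'_{T_*}$ as in Lemma \ref{twist}.

\medskip
\noindent{\bf Step 2: A proper family.} Consider $\CA$-modules on the geometric fibers of $C'_T\to T$ which are torsion free of rank $p$ and have Euler characteristic $\chi$. At the generic point of the curve such a module is simple. Indeed, $\CA$ is there either central simple of degree $p$, or local with a residue field of degree $p$. So all these modules are stable. By \cite[Theorem 1.1]{L}, they have a quasi-projective coarse moduli space
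\[
\Pi:\mathfrak X\to T.
\]
This morphism is proper. Over a discrete valuation ring, we extend the module on the generic fiber to a coherent $\CA$-module and take its double dual. As the total space is an integral Gorenstein surface, the result has depth $2$. So it is flat with torsion free special fiber.

\medskip
\noindent{\bf Step 3: The fibers.} Over $T_0$, the nilpotent ideal in Proposition \ref{quant}(b) kills each of our modules at the generic point, hence everywhere. So these modules are exactly the direct images of rank $1$ torsion free sheaves on the fibers of $C$. The resulting morphism from a compactified Jacobian of $C_{T_0}$ to $\mathfrak X|_{T_0}$ is proper and bijective on geometric points. Therefore
\[
R\Pi_*\BQ_\ell|_{T_0}\simeq A|_{T_0}.
\]
Over $T_*$, Morita equivalence shows that
\[
Q\times_B\Jbar{}^{\,0}_{C'}\to Q\times_{T}\mathfrak X,\qquad(\CV,F')\mapsto(\CV,\CV\otimes F')
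\]
is proper and bijective on geometric points. By Lemma \ref{twist},
\[
R\Pi_*\BQ_\ell|_{T_*}\simeq A'|_{T_*}.
\]
Both are isomorphisms of algebras.

\medskip
\noindent{\bf Step 4: Specialization.} Let $\Psi$ be the nearby cycle functor for $h:T\to\BA^1$. For any algebra object $E$ on $T$, the natural map $E|_{T_0}\to\Psi(E|_{T_*})$ is an algebra homomorphism. It is an isomorphism for $E=A'|_T$, because $T$ is smooth over $B\times\BA^1$ and $A'$ comes from $B$; see \cite[Th.~finitude, 2.16]{SGA}. Taking $E=R\Pi_*\BQ_\ell$ and restricting to the section $B\to T_0$, we get an algebra homomorphism
\[
\mathrm{sp}:A\to A'.
\]
The relative Frobenius of $\Jbar_C$ over $B$ gives $\Fr^*:A'\to A$. We define
\[
\phi:=\Fr^*\circ\mathrm{sp}:A\to A .
\]

\medskip
\noindent{\bf Step 5: Nonsingular curves.} We restrict to the locus of nonsingular curves, and put $V'=\CH^1(A')$. The determinant over $\CO_{C'}$ defines a morphism from $\mathfrak X$ to a component of $\Pic_{C'/B}$, and hence a map $V'|_T\to R^1\Pi_*\BQ_\ell$. Over $T_*$ we have
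\[
\det(\CV\otimes F')=\det\CV\otimes F'^{\otimes p},
\]
so this map is multiplication by $p$ under the identification of Step 3. Over $T_0$, the morphism $F\mapsto\det(\Fr_*F)$ is a translate of the norm map, which is the relative Frobenius of the Jacobian. By the functoriality of specialization,
\[
\mathrm{sp}\circ\Fr^*=p\quad\text{on }V'.
\]
Since $\Fr^*$ is an isomorphism, $\phi$ acts by $p$ on $R^1\pi_*\BQ_\ell$. This proves Proposition \ref{endo} and Theorem \ref{thmA}.\qed

\section{Proofs of Theorems \ref{thmB} and \ref{thmC}}

The morphism $\pi$ is flat and a local complete intersection \cite{AIK}. We denote by $\Omega_\pi$ its virtual cotangent bundle, and define classes on the base by
\[
v:=\pi_*e^\theta,\qquad w:=\log v,\qquad u:=-v^{-1}\,\pi_*\left(\ch_2(\Omega_\pi)\,e^\theta\right).
\]
A subscript $k$ denotes the component in $H^{2k}$. The classes $u$ and $w_k$, $k\geq2$, do not change when a class from the base is added to $\theta$. They are additive for fiber products.

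\begin{thm}\label{formulas}
For $g\geq2$ we have
\begin{gather*}
w_2=-\frac{1}{1440}\,\nu_*\kappa,\qquad w_3=\frac{1}{181440}\,\nu_*(\kappa^2+5\kappa K),\\
u_3=\frac{1}{360}\,\nu_*(\kappa^2-\kappa K).
\end{gather*}
\end{thm}

Both sides are pulled back from the stack $\mathfrak B_g$ of integral locally planar curves of genus $g$. This stack is nonsingular and versal for the singularities, and we prove the formulas there. We call the differences between the two sides the \emph{defects}.

For $g\geq3$ it will be useful to allow also curves with one \emph{elliptic tail}. These are the curves $C_0\cup E$, where $C_0$ and $E$ are integral and locally planar of genera $g-1$ and $1$, and meet in a single node. In this case $Z$ excludes the separating node. The space $\Jbar_C$ parameterizes rank $1$ torsion free sheaves $F$ which are invertible at that node and satisfy $\chi(F)=\chi(F|_E)=0$. This is a fine compactified Jacobian \cite{E2, MRV}. The exact sequence
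\[
0\to F|_{C_0}(-C_0\cap E)\to F\to F|_E\to0
\]
identifies it with $\Jbar_{C_0}\times\Jbar_E$, and identifies $\theta$ with the sum of the two theta classes. So along the divisor of such curves, each defect is the sum of the defects of $C_0$ and $E$.

\subsection{Nodal curves}
Let $\mathfrak N_g$ be the stack of nodal curves which are integral or, if $g\geq3$, have one elliptic tail as above. Let $\BE$ be the Hodge bundle and $\lambda=c_1(\BE)$. Put
\[
\beta(\kappa):=\int_0^1e^{s(1-s)\kappa/2}\,ds=1+\frac{\kappa}{12}+\frac{\kappa^2}{240}+\frac{\kappa^3}{6720}+\cdots .
\]

\begin{prop}\label{nodal}
On $\mathfrak N_g$ we have
\[
w=\frac\lambda2-\nu_*\frac{\log\beta(\kappa)}{\kappa},\qquad u=\nu_*\frac1{\beta(\kappa)}.
\]
In particular the defects vanish on $\mathfrak N_g$.
\end{prop}

\begin{proof}
The last claim follows from $K|_Z=0$ and the expansions
\[
\log\beta=\frac\kappa{12}+\frac{\kappa^2}{1440}-\frac{\kappa^3}{181440}+\cdots,\qquad\frac1\beta=1-\frac\kappa{12}+\frac{\kappa^2}{360}+\cdots .
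\]

Let $\nu_k:Z_k\to\mathfrak N_g$ parameterize curves with $k$ ordered nonseparating nodes, each with ordered branches $x_i,y_i$. Its normal bundle has Chern roots $-\kappa_i$, where $\kappa_i=\psi_{x_i}+\psi_{y_i}$. Let $\pi_k:M_k\to Z_k$ be the compactified Jacobian of the partial normalization at these nodes, defined by the same conditions on Euler characteristics. Direct image gives $\iota_k:M_k\to\Jbar_C$, and $\iota_k^*\theta=\theta$. Put $v^{(k)}=\pi_{k*}e^\theta$.

\medskip
\noindent{\bf Step 1: Integrals on the strata.} Write $F_x$ for the first Chern class of the fiber of the universal sheaf at a marking $x$, and set
\[
\xi_i:=F_{y_i}-F_{x_i}+\tfrac12(\psi_{x_i}-\psi_{y_i}).
\]
Since $\theta=-c_1(R\Gamma(F))$, translation by $\CO(\sum s_i(x_i-y_i))$ pulls $\theta$ back to $\theta+\sum(s_i\xi_i+s_i^2\kappa_i/2)$. Therefore
\begin{equation}\label{gauss}
\pi_{k*}\,e^{\theta+\sum s_i\xi_i}=v^{(k)}\prod_ie^{-s_i^2\kappa_i/2}.
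\end{equation}
This holds for integers $s_i$, and hence identically.

Put $G=F(\sum x_i)$. The product over $M_k$ of the bundles of one-dimensional quotients of $G|_{x_i}\oplus G|_{y_i}$ maps birationally to the pullback of $\Jbar_C$ to $Z_k$; this is the presentation scheme of \cite{AK}. On it, $\theta$ becomes $\theta(G)$ plus the sum of the hyperplane classes. Pushing forward to $M_k$, we find that $e^\theta$ becomes $e^\theta\prod_i\int_0^1e^{s(\xi_i+\kappa_i/2)}ds$. With (\ref{gauss}) this gives
\begin{equation}\label{restr}
\nu_k^*v=v^{(k)}\prod_i\beta(\kappa_i).
\end{equation}

\medskip
\noindent{\bf Step 2: The tangent bundle.} Near a sheaf which is not invertible at $k$ nodes, $\pi$ is the product of a smooth map and $k$ maps $(a,b)\mapsto ab$. The normal bundle of $\iota_k$ is the sum of the local $\mathcal{E}xt^1$ groups of the sheaf at these nodes. Its Chern roots are
\[
a_i=F_{y_i}-F_{x_i}-\psi_{y_i}=\xi_i-\kappa_i/2,\qquad b_i=-\xi_i-\kappa_i/2 .
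\]
The action of the Jacobian identifies the relative logarithmic tangent bundle with $\pi^*\BE^\vee$. By \cite{M}, the even Chern characters of $\BE$ vanish in positive degree. Comparing the ordinary and logarithmic tangent bundles, we obtain
\begin{equation}\label{todd}
-\ch_2(\Omega_\pi)=\tfrac12\iota_{1*}1,\qquad\td(\Omega_\pi^\vee)=e^{-\lambda/2}\sum_{k\geq0}\frac{1}{2^kk!}\,\iota_{k*}\prod_{i=1}^kr(a_i,b_i),
\end{equation}
where $r$ is defined by $\td(a)\td(b)/\td(a+b)=1+ab\,r(a,b)$. The first equation and (\ref{restr}) give the formula for $u$.

\medskip
\noindent{\bf Step 3: Riemann--Roch.} In terms of Bernoulli numbers,
\[
(a+b)\,r(a,b)=\rho(a)+\rho(b),\qquad\rho(a):=\sum_{j\geq1}\frac{B_{2j}}{(2j)!}a^{2j-1}.
\]
Let $\langle-\rangle$ be the $\BQ[[\kappa]]$-linear functional on power series in $\xi$ with $\langle e^{s\xi}\rangle=e^{-s^2\kappa/2}$. For $a=\xi-\kappa/2$ and $b=-\xi-\kappa/2$, we have
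\[
\langle e^{sa}\rangle=\langle e^{sb}\rangle=\varphi(s):=e^{-s(s+1)\kappa/2}.
\]
The function $\varphi$ is invariant under $s\mapsto-1-s$. So the Euler--Maclaurin formula on $[-1,0]$ gives
\[
-\kappa\,\langle r\rangle=2\sum_{j\geq1}\frac{B_{2j}}{(2j)!}\varphi^{(2j-1)}(0)=\frac{\varphi(-1)+\varphi(0)}2-\int_{-1}^0\varphi(s)\,ds=1-\beta .
\]
By relative Kodaira vanishing, $R\pi_*\CO(\theta)$ is a line bundle. It is trivial, because the theta divisor contains no fiber. Applying Grothendieck--Riemann--Roch with (\ref{gauss}), (\ref{restr}), and (\ref{todd}), we get
\[
1=e^{-\lambda/2}\,v\sum_{k\geq0}\frac1{2^kk!}\,\nu_{k*}\prod_{i=1}^k\frac{\beta(\kappa_i)^{-1}-1}{-\kappa_i}=e^{-\lambda/2}\,v\,\exp\left(\nu_*\frac{\log\beta(\kappa)}{\kappa}\right).
\]
The second equality is the self-intersection formula for a normal crossing divisor whose branches have normal classes $-\kappa_i$. This proves the formula for $w$.
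\end{proof}

\subsection{Genus one and two}\label{low}
Let $\mathfrak W=[\BA^2/\BG_m]$ be the stack of Weierstrass cubics, so that $H^*(\mathfrak W,\BQ)=\BQ[\lambda]$. Here $\theta$ is the zero section, and
\[
K=\lambda,\qquad\kappa=-5\lambda,\qquad\nu_*1=12\lambda,\qquad-\ch_2(\Omega_\pi)=[Z]-\lambda^2/2 .
\]
Thus $v=(1-e^{-\lambda})/\lambda$ and $u=12\lambda/v-\lambda^2/2$. We find $w_2=\lambda^2/24$, $w_3=0$, and $u_3=\lambda^3$. So the defects vanish on $\mathfrak W$.

A curve in $\mathfrak B_2$ is a double cover $y^2=f_6$ of its canonical image. Hence $\mathfrak B_2$ is the complement of the locus of squares in the vector bundle $\mathrm{Sym}^6\BE\otimes(\det\BE)^{-2}$ over $B\mathrm{GL}_2$. Let $a,b$ be the Chern roots of $\BE$. By comparing weights under the squaring map, the class of this locus is a nonzero multiple of
\[
\Delta=(a+b)(3a-b)(a-3b).
\]
For a polynomial $P$ we have $q_*P(K)=2(P(a)-P(b))/(a-b)$. The equation $y^2=f_6$ gives
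\[
\kappa=2\lambda-5K,\qquad[Z]=(3K-\lambda)(4K-\lambda).
\]
The Abel map identifies $C$ with the theta divisor. By adjunction,
\[
\theta|_C=K-\lambda,\qquad-\ch_2(\Omega_\pi)|_C=[Z]-\ch_2(\BE).
\]
Writing $c=ab$, we obtain
\[
w_2=\frac{\lambda^2-3c}{36},\qquad w_3=-\frac{\lambda(2\lambda^2-9c)}{1620},\qquad u_3=\frac{5\lambda(\lambda^2-3c)}{18},
\]
while $\nu_*\kappa=-40(\lambda^2-3c)$ and $\nu_*(\kappa^2-\kappa K)=136\lambda^3-492\lambda c$. The three defects are therefore $0$, $-\Delta/3780$, and $-\Delta/30$. They vanish on $\mathfrak B_2$, which proves Theorem \ref{formulas} for $g=2$.

\subsection{Proof of Theorem \ref{formulas}}
We now assume $g\geq3$.

\medskip
\noindent{\bf $\bullet$ Cusps.} Let $\mathfrak S$ be the stack of curves with exactly one cusp and otherwise nodes, which are either integral or have the cusp on an elliptic tail. Then $\mathfrak U=\mathfrak N_g\cup\mathfrak S$ is open in the stack of reduced locally planar curves, and $\mathfrak S\subset\mathfrak U$ is nonsingular and closed of codimension $2$.

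Let $\mathfrak M$ be the stack of pointed integral nodal curves of genus $g-1$. Normalizing the cusp gives a pointed curve, whose marked point may lie on a rational tail. This identifies
\[
\mathfrak S\simeq\mathfrak M\times[\BA^1/\BG_m].
\]
The locus $\mathfrak S_0=\mathfrak M\times B\BG_m$ of cuspidal tails has the same cohomology as $\mathfrak S$. The automorphism group $\BG_m$ of the tail acts on the deformations of the cusp with weights $4$ and $6$. So the Euler class of the normal bundle of $\mathfrak S$ is not a zero divisor. As in \cite[Section 13]{AB}, the Gysin sequence shows that
\[
H^*(\mathfrak U,\BQ)\to H^*(\mathfrak N_g,\BQ)\oplus H^*(\mathfrak S_0,\BQ)
\]
is injective. The defects vanish on $\mathfrak N_g$ by Proposition \ref{nodal}. They vanish on $\mathfrak M\times\mathfrak W\supset\mathfrak S_0$ by additivity, Proposition \ref{nodal} in genus $g-1$, and Section \ref{low}. Hence they vanish on $\mathfrak U$.

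\medskip
\noindent{\bf $\bullet$ Higher singularities.} By versality, the complement of $\mathfrak U\cap\mathfrak B_g$ in $\mathfrak B_g$ has codimension $3$. Its only component of that codimension is the closure of the locus of curves with a tacnode. So the first defect vanishes on $\mathfrak B_g$, and the other two lie in the space
\begin{equation}\label{kernel}
\ker\left(H^6(\mathfrak B_g,\BQ)\to H^6(\mathfrak U\cap\mathfrak B_g,\BQ)\right),
\end{equation}
which has dimension at most $1$.

The class $\epsilon=\nu_*(K(5K+\kappa))$ also lies in (\ref{kernel}). Indeed, over $\mathfrak U\cap\mathfrak B_g$ the class $K|_Z$ is supported on the divisor of cusps. There $K=-\psi$ and $\kappa=5\psi$, where $\psi$ is the cotangent class on the normalization.

Now take a $K3$ surface with Picard group $\BZ L$ and $L^2=2g-2$, and pull back to $|L|\simeq\BP^g$. Here $\kappa=0$ and $K$ is ample, so $\epsilon\neq0$. Hence (\ref{kernel}) injects into $H^6(|L|,\BQ)$. On the other hand $\Theta^{g+1}=0$ for this family, by Theorem \ref{thmA} or by \cite{BMSY}. So both sides of each formula vanish on $|L|$. The defects are therefore zero.\qed

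\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{canonical}(b) we have $\Theta^{g+1}=0$, and this is all we use. Computing with $\Theta$ in place of $\theta$, we get $v=1$ and $w_2=w_3=u_3=0$. Theorem \ref{formulas} then gives
\[
\nu_*\kappa=0,\qquad\nu_*(\kappa^2)=\nu_*(\kappa K)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
A numerically trivial line bundle on a projective scheme has a power which is algebraically trivial \cite[Theorem 9.6.3]{K}. So (d) implies $\kappa=0$, and hence (a) by Theorem \ref{thmA}. Clearly (a) implies (b), and (b) implies (c) by Proposition \ref{canonical}.

Assume (c). We may suppose that $d=\dim Z\geq1$. Let $H$ be the pullback to $Z$ of an ample class on $B$; it is ample since $\nu$ is finite. By the proof of Theorem \ref{thmB},
\[
\kappa\cdot H^{d-1}\cdot[Z]=0,\qquad\kappa^2\cdot H^{d-2}\cdot[Z]=0\quad(d\geq2).
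\]
If $Z$ is irreducible, (d) follows from the Hodge index theorem, in the form of \cite[Theorem 9.6.3]{K}. If the curves are nodal, then $\kappa=\psi_1+\psi_2$ is nef. So $\kappa\cdot H^{d-1}$ vanishes on every component of $Z$, and a nef class with this property is numerically trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
The four types of surfaces are exactly those with $K_S$ numerically trivial. For them $\kappa=0$, and (a), (b), (c) hold by Theorem \ref{thmA}.

Conversely, each of the three conditions implies (c), and hence $\nu_*\kappa=\nu_*(\kappa^2)=0$. Let $H$ be the hyperplane class of $|L|$. The scheme $Z\subset S\times B$ is the zero locus of the first jet of the universal section, so
\[
[Z]=(L+H)^3+K_S(L+H)^2+c_2(S)(L+H).
\]
Since $\kappa=K_S|_Z$, we get
\[
\nu_*\kappa=(3K_S\cdot L+K_S^2)\,H^2,\qquad\nu_*(\kappa^2)=K_S^2\,H^3 .
\]
Restricting to $\BP^3$ gives $K_S^2=K_S\cdot L=0$. By the Hodge index theorem, $K_S$ is numerically trivial.
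\end{proof}

\end{document}
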